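# Noncommutative deformations decide the contractibility of rational curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a connected union of smooth rational curves contracts to a point, with vanishing higher direct images, if and only if its noncommutative deformation algebra is finite dimensional. The ambient space may have any dimension, singularities and characteristic. For Calabi–Yau threefolds this is the contraction conjecture of Brown and Wemyss. We also classify crepant divisor-to-curve contractions of smooth threefolds with irreducible central fibre, which proves the divisor-to-curve case of the Donovan–Wemyss conjecture.

## 1. Introduction

Let $k$ be an algebraically closed field. Let $\mathfrak X$ be a noetherian formal $k$-scheme whose reduced scheme is a connected curve
$$C=C_1\cup\dots\cup C_n,\qquad C_j\cong\mathbb P^1.$$
For example, $\mathfrak X$ may be the completion of a variety or a complex space along $C$. We assume nothing about how the components meet. Let $\Lambda$ be the $n$-pointed noncommutative deformation algebra of $\mathcal O_{C_1},\dots,\mathcal O_{C_n}$, recalled in §2.

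A *contraction* of $\mathfrak X$ is a projective morphism $\pi\colon\mathcal X\to\operatorname{Spec}R$, with $R$ a complete noetherian local $k$-algebra with residue field $k$, such that:

- $\mathfrak X$ is the completion of $\mathcal X$ along the closed fibre;
- $\pi_*\mathcal O=\mathcal O$;
- $\pi$ is an isomorphism away from the closed point.

The contraction is *rational* if also $R^1\pi_*\mathcal O=0$.

### What was known

On a smooth surface, contractibility is decided by intersection numbers (Grauert [Gr], Artin [A1]). In higher dimension a negative normal bundle is sufficient [Gr] but not necessary: Laufer [La] found contractible curves with normal bundle $\mathcal O(1)\oplus\mathcal O(-3)$. Reid [Re] settled the case $\mathcal O\oplus\mathcal O(-2)$. Jiménez [Ji] gave a criterion for a single smooth curve, and Zerger [Ze] treated chains of curves of length one in threefolds.

Donovan and Wemyss [DW1, DW2] introduced $\Lambda$ into the subject. They showed that it is finite dimensional when $C$ is the exceptional locus of a rational contraction of a normal variety. The converse is the content of the following conjecture, which [We, §1.6] also credits to Kawamata.

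**Contraction conjecture** (Brown–Wemyss [BW2, Conjecture 1.5]). *If $C$ lies in a Calabi–Yau threefold, then $\mathfrak X$ has a contraction if and only if $\dim\Lambda<\infty$.*

This was open even for one curve with normal bundle $\mathcal O(1)\oplus\mathcal O(-3)$. It guided the recent classification of smooth single-curve flops [BW4], for which it was checked directly on explicit families (see [We, §1.6]). Bi [Bi] has since proved that every finite dimensional local Jacobi algebra comes from *some* flop. That does not show that a *given* curve with this algebra contracts.

### What is new

**Theorem A.** *The formal scheme $\mathfrak X$ has a rational contraction if and only if $\dim_k\Lambda<\infty$. In that case the zeroth Fitting ideal of the versal noncommutative deformation is an ideal of definition of $\mathfrak X$ with ample conormal sheaf.*

**Corollary B.**

1. *If $C$ lies in a variety (respectively, a reduced complex space) and $\dim\Lambda<\infty$, then $C$ can be contracted to a point of an algebraic space (respectively, a complex space).*
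2. *Let $C$ lie in a smooth complex variety $M$ of dimension at least two, with $K_M\cdot C_j\le0$ for all $j$. Then $\mathfrak X$ has a contraction if and only if $\dim\Lambda<\infty$. In particular, the contraction conjecture holds for any number of curves.*

So the list in [BW4, Theorem 1.4] contains every neighbourhood of a smooth $K$-trivial rational curve in a smooth threefold with $\dim\Lambda<\infty$. Also, [BW2] computes $\Lambda$ for the curves in that list as explicit Jacobi algebras, so their contractibility now follows uniformly from finite dimensionality.

Our second theorem concerns the other kind of crepant contraction. Following [BW4, Definition 9.1], a *divisor-to-curve contraction* is a crepant projective birational morphism $\mathcal X\to\operatorname{Spec}R$ over $\mathbb C$, where $\mathcal X$ is regular, $R$ is a complete local non-isolated cDV singularity, and the reduced closed fibre is $\mathbb P^1$.

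The Donovan–Wemyss conjecture says that $\Lambda$ determines $R$. It is known for flops [JKM]. For divisor-to-curve contractions the possible algebras are known [BW4, Corollary 1.8], but the conjecture was open [BW3, §4.2], [BW4, §1.6].

**Theorem C.** *The bases of divisor-to-curve contractions are exactly the rings $\mathbb C[[X,Y,Z,T]]/(f)$ in the following table, where $Z^\infty$ and $p^\infty$ mean $0$. Each is the base of exactly one such contraction.*

| Type | $f$ | $\Lambda^{\rm ab}$ |
|---|---|---|
| A | $T^2-XY$ | $\mathbb C[[p]]$ |
| D, $1\le m\le\infty$ | $T^2-ZX^2+Y^2(Y+Z^m)$ | $\mathbb C[[p,q]]/(pq,\ q^2+p^{2m})$ |
| E | $X^5-3X^2YZ+XY^3+Z^3-T^2$ | $\mathbb C[[p,q]]/(3p^2+q^3,\ pq^2)$ |

*Consequently, two divisor-to-curve contractions have isomorphic bases if and only if their algebras $\Lambda$ are isomorphic. Even the abelianisation $\Lambda^{\rm ab}$ suffices.*

The examples of types D and E are due to Brown and Wemyss [BW1], [BW4, Proposition 1.7]. The new assertion is that there are no others. By inspection, the general hyperplane sections have types $A_1,D_4,E_6$. This is the analogue of the Katz–Morrison theorem that [BW4] also leaves open.

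### The idea for Theorem A

Contracting a curve by finding a nonreduced structure with ample conormal sheaf is a classical method [Gr, Ji, An]. The difficulty is to find that structure. When $\Lambda$ is finite dimensional, the versal deformation is a coherent sheaf $E$ with no further extensions by the sheaves $\mathcal O_{C_j}(-1)$. This forces the generators of $E$ to have degree $\le0$ on each curve, and its relations to have degree $\ge0$. The minors of its presentation matrix are therefore positive.

## 2. Preliminaries

All sheaves are coherent. Since $C$ has dimension one, $H^2$ vanishes on $\mathfrak X$, so $H^1$ is right exact. Let $I$ and $I_j$ be the ideals of $C$ and $C_j$. For a sheaf $G$ put $G_j=G/I_jG$.

### The deformation algebra

Choose a line bundle on $C$ of degree one on each component. It extends to a line bundle $L$ on $\mathfrak X$, because the obstructions lie in $H^2$. Twisting by $L^{-1}$ identifies $\Lambda$ with the deformation algebra of the sheaves
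$$S_j=\mathcal O_{C_j}(-1).$$

We use Kawamata's construction [Ka, §§3–4]. Put $F^0=\bigoplus_jS_j$, and define $F^{m+1}$ by the universal extension
$$0\to\bigoplus_j\operatorname{Ext}^1(F^m,S_j)^*\otimes S_j\to F^{m+1}\to F^m\to0 .$$
The connecting map for $\operatorname{Hom}(-,S_j)$ is an isomorphism. Hence
$$\operatorname{Hom}(F^m,S_j)=k,\tag{1}$$
spanned by the projection through $F^0$.

Kawamata shows that the $F^m$ form the versal deformation. More precisely, $\Lambda=\varprojlim\operatorname{End}(F^m)$, the transition maps are surjective, and $F^m$ is a flat deformation of $F^0$ over $\operatorname{End}(F^m)$. Thus $\dim\operatorname{End}(F^m)$ is the number of factors $S_j$ in $F^m$. This number equals $\ell(F^m)$, the sum of the lengths of $F^m$ at the generic points of $C$. Therefore
$$\dim\Lambda<\infty\iff\ell(F^m)\text{ is bounded}\iff\operatorname{Ext}^1(F^m,S_j)=0\text{ for some }m\text{ and all }j.\tag{2}$$

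### Positivity

Call a sheaf $G$ *nef* if every $G_j$ is globally generated on $C_j$. Call it *ample* if every $G_j(-1)$ is globally generated. Quotients and tensor products of nef sheaves are nef.

Let $\mathcal T$ be the class of sheaves having a finite filtration in which each factor is an $\mathcal O_{C_j}$-module, for some $j$, with $H^1=0$.

**Lemma 2.1.** *Sheaves in $\mathcal T$ have $H^1=0$. The class $\mathcal T$ is closed under extensions, quotients, and tensor products with nef sheaves.*

*Proof.* Only the last assertion needs comment. Let $G\in\mathcal T$ and let $N$ be nef. Then $G\otimes N$ is filtered by quotients of the sheaves $Q\otimes N_j$, where $Q$ is a factor of $G$ lying on $C_j$. Each $Q\otimes N_j$ is a quotient of a sum of copies of $Q$, so it has $H^1=0$. ∎

## 3. Finite dimension implies contractibility

Assume $\dim\Lambda<\infty$. By (1) and (2), there is a sheaf $E=F^m\in\mathcal T$ with
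$$\operatorname{Hom}(E,S_j)=k,\qquad\operatorname{Ext}^1(E,S_j)=0\qquad\text{for all }j.\tag{3}$$
Put $T_j=\mathcal Tor_1^{\mathcal O_{\mathfrak X}}(E,\mathcal O_{C_j})$.

**Lemma 3.1.** *There is an integer $r\ge1$ such that $E_j\cong\mathcal O(-1)\oplus\mathcal O^{r-1}$ for every $j$. Every $T_j$ is globally generated.*

*Proof.* For the inclusion $i\colon C_j\to\mathfrak X$ we have $R\operatorname{Hom}_{\mathfrak X}(E,S_j)=R\operatorname{Hom}_{C_j}(Li^*E,\mathcal O(-1))$. In low degrees this gives the exact sequence
$$0\to\operatorname{Ext}^1_{C_j}(E_j,\mathcal O(-1))\to\operatorname{Ext}^1_{\mathfrak X}(E,S_j)\to\operatorname{Hom}_{C_j}(T_j,\mathcal O(-1))\to\operatorname{Ext}^2_{C_j}(E_j,\mathcal O(-1)).$$
The last group vanishes because $C_j$ is a smooth curve. By (3), the first and third groups vanish too.

A sheaf on $\mathbb P^1$ is a sum of a torsion sheaf and line bundles. The vanishing of the third group says that the line bundles in $T_j$ have degree $\ge0$. So $T_j$ is globally generated.

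The vanishing of the first group says that $E_j$ is torsion free, with all summands of degree $\le0$. Since $\operatorname{Hom}(E_j,\mathcal O(-1))=k$, one summand is $\mathcal O(-1)$ and the rest are trivial.

Finally, the rank of $E_j$ is $\dim E\otimes k(p)$ for any closed point $p\in C_j$. It is independent of $j$ because $C$ is connected. ∎

Define two Fitting ideals:
$$\mathfrak a=\operatorname{Fitt}_{r-1}(E),\qquad\mathfrak b=\operatorname{Fitt}_0(E).$$

**Proposition 3.2.** *Both ideals are contained in $I$ and contain a power of $I$. The ideal $\mathfrak a$ is nef, and $\mathfrak b$ is ample. The sheaf $E/\mathfrak aE$ is locally free of rank $r$ over $\mathcal O/\mathfrak a$.*

*Proof.* By Nakayama's lemma there are local presentations
$$0\to K\to P\to E\to0$$
with $P$ free of rank $r$. The surjections $P_j\to E_j$ are isomorphisms by Lemma 3.1. Hence $K\subset IP$, and the Tor sequence gives a natural isomorphism $T_j\cong K_j$.

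By definition, $\mathfrak a$ is generated by the coordinates of sections of $K$, and $\mathfrak b$ is generated by the determinants of $r$-tuples of such sections. In other words, there are surjections
$$K\otimes P^\vee\twoheadrightarrow\mathfrak a,\qquad{\textstyle\bigwedge^r}K\otimes(\det P)^{-1}\twoheadrightarrow\mathfrak b.\tag{4}$$
In particular $\mathfrak b\subset\mathfrak a\subset I$. Some power $I^N$ kills $E$, so $I^NP\subset K$ and $I^{Nr}\subset\mathfrak b$. Also $K\subset\mathfrak aP$, so $E/\mathfrak aE=P/\mathfrak aP$.

Restricting (4) to $C_j$ gives local surjections
$$T_j\otimes E_j^\vee\twoheadrightarrow\mathfrak a/I_j\mathfrak a,\qquad{\textstyle\bigwedge^r}T_j\otimes(\det E_j)^{-1}\twoheadrightarrow\mathfrak b/I_j\mathfrak b.\tag{5}$$

These maps do not depend on the presentation. Indeed, given a second presentation $P'\to E$ of rank $r$, the identity of $E$ lifts locally to a map $g\colon P\to P'$. It is an isomorphism by Nakayama's lemma, and it carries $K$ onto $K'$. The pairings (4) are invariant under $g$, and $g$ induces the identity on $E_j$ and on $T_j$.

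So the maps (5) glue to surjections on all of $C_j$. By Lemma 3.1, $T_j$ and $E_j^\vee$ are globally generated and $(\det E_j)^{-1}=\mathcal O(1)$. Thus $\mathfrak a$ is nef and $\mathfrak b$ is ample. ∎

The ideal $\mathfrak a$ gives a vanishing theorem, and $\mathfrak b$ then gives the contraction.

**Proposition 3.3.** *Every nef sheaf $N$ satisfies $H^1(\mathfrak X,N)=0$. Every ample sheaf on $\mathfrak X$ is globally generated.*

*Proof.* Let $V$ be the $\mathcal O/\mathfrak a$-dual of $E/\mathfrak aE$. Then $V_j=E_j^\vee$, so $V$ is nef. The evaluation map $E\otimes V\to\mathcal O/\mathfrak a$ is surjective, and $E\in\mathcal T$. Lemma 2.1 gives $\mathcal O/\mathfrak a\in\mathcal T$.

The sheaf $\mathfrak a^mN/\mathfrak a^{m+1}N$ is a quotient of $(\mathcal O/\mathfrak a)\otimes\mathfrak a^{\otimes m}\otimes N$. Since $\mathfrak a$ and $N$ are nef, it lies in $\mathcal T$. Hence $H^1(N/\mathfrak a^mN)=0$ for all $m$. The spaces $H^0(N/\mathfrak a^mN)$ are finite dimensional, so they satisfy the Mittag-Leffler condition. Passing to the limit gives $H^1(\mathfrak X,N)=0$.

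Now let $G$ be ample, and let $\mathfrak m_p$ be the ideal of a closed point $p$. Modulo torsion, $(\mathfrak m_p)_j$ is $\mathcal O$ or $\mathcal O(-1)$. So $\mathfrak m_p\otimes G$ is nef, and so is its quotient $\mathfrak m_pG$. Thus $H^1(\mathfrak m_pG)=0$, and $H^0(G)\to G/\mathfrak m_pG$ is onto. ∎

**Construction of the contraction.** By Proposition 3.3, finitely many global functions $g_1,\dots,g_s$ generate $\mathfrak b$. Since $\mathfrak b$ is an ideal of definition, they define an adic morphism
$$\mathfrak X\to\operatorname{Spf}k[[t_1,\dots,t_s]].$$
Its closed fibre is a proper thickening of $C$, on which $L$ is ample. By Grothendieck's algebraisation theorem [EGA, 5.4.5], $\mathfrak X$ is the completion of a projective $k[[t_1,\dots,t_s]]$-scheme $\mathcal X$.

The ring $R=H^0(\mathcal X,\mathcal O)$ is finite over $k[[t_1,\dots,t_s]]$, and it is local because $C$ is connected. We obtain a projective morphism $\pi\colon\mathcal X\to\operatorname{Spec}R$ with $\pi_*\mathcal O=\mathcal O$ and reduced closed fibre $C$. The theorem on formal functions and Proposition 3.3 give $H^1(\mathcal X,\mathcal O)=H^1(\mathfrak X,\mathcal O)=0$.

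It remains to show that $\pi$ is an isomorphism over the punctured spectrum $U$. Regard $\mathfrak b=(g_1,\dots,g_s)$ as an ideal on $\mathcal X$, and form $\mathbb P(\mathfrak b)=\operatorname{Proj}\operatorname{Sym}\mathfrak b$.

As a set, the closed fibre of $\mathbb P(\mathfrak b)$ over $R$ is the union of the $\mathbb P(\mathfrak b_j)$. Since $\mathfrak b$ is ample, each of these embeds in some $\mathbb P(\mathcal O(1)^{N})=\mathbb P^1\times\mathbb P^{N-1}$, where the tautological bundle is $\mathcal O(1,1)$. So the tautological bundle of $\mathbb P(\mathfrak b)$ is ample on the closed fibre. It is therefore ample over $R$ [EGA, 4.7.1].

Over $U$ we have $\mathfrak b=\mathcal O$, so there $\mathbb P(\mathfrak b)=\mathcal X$ and the tautological bundle is trivial. A proper morphism for which $\mathcal O$ is relatively ample is finite. As $\pi_*\mathcal O=\mathcal O$, the morphism $\pi$ is an isomorphism over $U$.

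This proves the "if" direction and the last assertion of Theorem A.

## 4. The converse, and Corollary B

For normal varieties the converse is due to Donovan and Wemyss. We give a proof that needs no normality. It uses a bundle of Van den Bergh [VdB] and the category of acyclic sheaves studied in [BB].

Let $\pi\colon\mathcal X\to\operatorname{Spec}R$ be a rational contraction. Its fibres have dimension at most one, so $H^1$ is right exact on $\mathcal X$. By Grothendieck's existence theorem, $L$ extends to $\mathcal X$. Generators of the $R$-module $H^1(L^{-1})$ define an extension
$$0\to L^{-1}\to N\to\mathcal O^s\to0$$
with $H^1(N)=0$.

Let $K\subset N$ be the subsheaf generated by global sections, and put $E=N/K$. Then $H^0(K)=H^0(N)$ and $H^1(K)=0$. Hence $E$ is *acyclic*, meaning that $H^0(E)=H^1(E)=0$. It is supported on $C$, because $\pi$ is an isomorphism elsewhere.

Since $S_j$ is acyclic, we have $\operatorname{Hom}(K,S_j)=0$ and
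$$\operatorname{Ext}^i(N,S_j)=\operatorname{Ext}^i(L^{-1},S_j)=H^i(\mathbb P^1,\mathcal O).$$
It follows that $\operatorname{Hom}(E,S_j)=k$ and $\operatorname{Ext}^1(E,S_j)=0$. Choose a map $E\to F^0$ with all components nonzero. It lifts successively to maps $\varphi_m\colon E\to F^m$.

We claim that $\varphi_m$ is surjective. The image of a map between acyclic sheaves is acyclic, being a subsheaf of one and a quotient of the other. So acyclic sheaves form an abelian subcategory. Each $S_j$ is simple in it.

If the cokernel of $\varphi_m$ were nonzero, it would have finite length in this category, with factors among the $S_j$. There would then be a nonzero map $F^m\to S_j$ vanishing on the image of $\varphi_m$. This contradicts (1) and the choice of $E\to F^0$.

Therefore $\ell(F^m)\le\ell(E)$ for all $m$, and $\dim\Lambda<\infty$ by (2). Theorem A is proved. ∎

*Proof of Corollary B.* (1) The completion of a contraction is a formal modification in Artin's sense. By [A2, Theorem 3.1], a formal modification whose source is the completion of a variety along a closed subset is induced by a contraction of that variety to an algebraic space.

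In the analytic case, $\mathfrak b$ contains a power of $I$, so it comes from a coherent analytic ideal with zero set $C$. Its conormal sheaf is ample. Grauert's criterion [Gr, §3, Satz 8] says that a compact analytic set defined by such an ideal can be contracted to a point.

(2) Any contraction of $\mathfrak X$ extends, as in (1), to a proper birational morphism from $M$. The divisor $-K_M$ is relatively nef, so the contraction is rational by relative Kawamata–Viehweg vanishing. Now apply Theorem A. ∎

## 5. Divisor-to-curve contractions

Let $\mathcal X\to\operatorname{Spec}R$ be a divisor-to-curve contraction, with completion $\mathfrak X$ along $C\cong\mathbb P^1$. Then $H^0(\mathfrak X,\mathcal O)=R$ and $H^1(\mathfrak X,\mathcal O)=0$. We show that $R$ is a higher-weight perturbation of one of three weighted homogeneous hypersurfaces. We then determine the perturbations that remain non-isolated.

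We use one classification result, [BW4, Corollary 1.8]: *$\Lambda$ is the Jacobi algebra in $\mathbb C\langle\!\langle x,y\rangle\!\rangle$ of $x^2$, of $x^2y+\varepsilon y^{2m-1}$ with $m\ge2$ and $\varepsilon\in\{0,1\}$, or of $x^3+xy^3$.*

The ring $H=\Lambda^{\rm ab}$ is the complete local ring of the Hilbert scheme at $[C]$. It is the ordinary Milnor algebra of the same polynomial. So one of the following holds.

- **(A)** $H\cong\mathbb C[[p]]$.
- **(D)** $H$ has embedding dimension two, and the quadratic parts of its relations span a plane.
- **(E)** $H$ has embedding dimension two, the quadratic parts of its relations span a line, and $\dim_{\mathbb C}H=7$.

In case (A), the normal bundle has degree $-2$ and a one-dimensional space of sections, so $I/I^2=\mathcal O\oplus\mathcal O(2)$. Its symmetric powers have no $H^1$. Hence $R$ has a filtration with associated graded ring
$$\bigoplus_mH^0(\operatorname{Sym}^m(I/I^2))=\mathbb C[X,Y,Z,T]/(T^2-XY).$$
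By the Morse lemma, $R$ is defined by $T^2-XY+h(Z)$. The singularity is not isolated, so $h=0$.

From now on we are in case (D) or (E), so that $I/I^2=\mathcal O(-1)\oplus\mathcal O(3)$.

### 5.1 Coordinates

The gluing below is the form used by Ferrari and Katz (see [BW2]). We show that it is always available.

**Lemma 5.1.** *The formal scheme $\mathfrak X$ is glued from $\operatorname{Spf}\mathbb C[a][[z,y]]$ and $\operatorname{Spf}\mathbb C[b][[w,v]]$ by*
$$b=a^{-1},\qquad w=a^{-1}z,\qquad v=a^3y+P,\qquad P=\sum_{i+j\ge3}\lambda_{ij}a^{2-j}z^{i+j-1}.\tag{6}$$
*Give $a$ weight $1$ and $z$ weight $3$. We may arrange that $P=P_0+(\text{terms of higher weight})$, where $P_0=z^2$ in case (D), and $P_0=a^2z^2+a^{-1}z^3$ in case (E).*

*Proof.* Take $L=\mathcal O(\Delta)$, where $\Delta$ is a formal divisor meeting $C$ transversally at one point. The sequence $0\to\mathcal O\to L\to L|_\Delta\to0$ and $H^1(\mathcal O)=0$ show that $L$ is globally generated. Choose $s_0,s_1\in H^0(L)$ restricting to a basis of $H^0(\mathcal O_C(1))$.

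Let $I'$ be the kernel of $I\to\mathcal O_C(-1)$. Since $H^0(\mathcal O/I')=\mathbb C$, we have $H^1(I')=0$, and hence $H^1(I'\otimes L)=0$. So some $s_2\in H^0(I\otimes L)$ generates $(I/I')\otimes L=\mathcal O_C$. Set
$$a=s_1/s_0,\qquad z=s_2/s_0,\qquad b=s_0/s_1,\qquad w=s_2/s_1.$$

Similarly $H^1(I)=0$, so the exponential map shows that line bundles on $\mathfrak X$ are determined by their degree. In particular there is a nowhere vanishing $3$-form $\Omega$.

On $\{s_0\ne0\}$, choose $y'$ with $I=(z,y')$ and write $\Omega=u\,da\wedge dz\wedge dy'$. Then $y=\int_0^{y'}u\,dy'$ satisfies $I=(z,y)$ and $\Omega=da\wedge dz\wedge dy$. Likewise choose $v$ on the other chart with $\Omega=-db\wedge dw\wedge dv$. Comparing the two expressions gives $\partial v/\partial y=a^3$. So $v=a^3y+P(a,z)$, with $P(a,0)=0$.

Translations of $y$ and $v$ remove from $P$ the monomials $a^ez^d$ with $e\ge3$ or $e\le-d$. This gives (6), except that terms with $i+j=2$ are not yet excluded.

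We next compute $H$. An infinitesimal deformation of $C$ is a section of the projection $(s_0:s_1)\colon\mathfrak X\to\mathbb P^1$. Regularity of $w$ forces $z=p+qa$. One can then solve for $y$ and $v$, uniquely, if and only if the coefficients of $a^2$ and $a$ in $P(a,p+qa)$ vanish. These coefficients are the partial derivatives of
$$W(p,q)=\sum\lambda_{ij}\frac{(i+j-1)!}{i!\,j!}\,p^iq^j .$$
Thus $H=\mathbb C[[p,q]]/(\partial_pW,\partial_qW)$, a formula due to Namba and Katz (see [BW2]). As $H$ has embedding dimension two, $\lambda_{ij}=0$ for $i+j=2$.

Now $I'=(y,z^2)$ on the first chart. The four cubic coefficients $\lambda_{ij}$ are the Čech coordinates of the class of the extension
$$0\to\mathcal O(-2)\to I'/II'\to\mathcal O(3)\to0$$
in $H^1(\mathbb P^1,\mathcal O(-5))$. This extension does not depend on our choices. As an $SL_2$-representation, $H^1(\mathcal O(-5))$ is the space of binary cubics, and the Čech monomials form a weight basis. Every binary cubic is equivalent to one of the form $\alpha p^3+\gamma pq^2$. So we may choose $s_0,s_1$ with $\lambda_{21}=\lambda_{03}=0$.

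In case (D) we then have $\lambda_{12}\ne0$.

In case (E) we have $\lambda_{12}=0$ and $\lambda_{30}\ne0$. If $\lambda_{04}\ne0$, then $W$ has type $E_6$ and $\dim H=6$. If $\lambda_{04}=\lambda_{13}=0$, then all terms of $W$ have weight at least $15$ when $p,q$ have weights $5,3$, and so $\dim H\ge8$. Hence $\lambda_{04}=0$ and $\lambda_{13}\ne0$.

The monomial with coefficient $\lambda_{ij}$ in (6) has weight $3i+2j-1$. Rescaling $(z,w)$ and $(y,v)$ gives the stated $P_0$. ∎

### 5.2 The homogeneous models

Let $M_0$ be the smooth variety glued from two copies of $\mathbb A^3$ by (6), with $P=P_0$. It has trivial canonical bundle. Give $b,w$ the weights $-1,2$. Give $(y,v)$ the weights $(3,6)$ in case (D) and $(5,8)$ in case (E). The gluing is then homogeneous.

In case (D), the functions
$$X=y=b^3v-bw^2,\qquad Y=ay=b^2v-w^2,\qquad Z=a^3y+z^2=v,\qquad T=zy=wY$$
are regular on $M_0$, with weights $3,4,6,6$. They satisfy
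$$f_0:=T^2-ZX^2+Y^3=0,$$
and $a=Y/X$, $z=T/X$.

In case (E), take
$$\begin{aligned}
X&=ay+z^2=b^2v-w^3,\\
Y&=a^2X-zy=v-wX,\\
Z&=azX+y^2=wY-w^2X+b^2X^2,\\
T&=zX^2-aXY+yZ,
\end{aligned}$$
with weights $6,8,10,15$. From $yX+zY=aZ$ and $yY+zZ=aX^2$ one obtains
$$aT=XZ-Y^2,\qquad zT=X^3-YZ,\qquad yT=Z^2-X^2Y.$$
Multiplying the definition of $T$ by $T$ now gives
$$f_0:=X^5-3X^2YZ+XY^3+Z^3-T^2=0.$$
In particular $T^2$, and hence $T$, is regular on both charts.

In both cases we have a birational morphism from $M_0$ to the normal hypersurface $\{f_0=0\}$. The formulas show that the fibre over the origin is $C$, as a set.

This morphism is proper near the origin. Indeed, in an integral relative compactification the fibre is connected by Zariski's main theorem, and $C$ is open and closed in it. Let $\mathfrak X_0$ be the completion of $M_0$ along $C$. Formal functions and Grauert–Riemenschneider vanishing give
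$$H^0(\mathfrak X_0,\mathcal O)=R_0:=\mathbb C[[X,Y,Z,T]]/(f_0),\qquad H^1(\mathfrak X_0,\mathcal O)=0.\tag{7}$$

**Lemma 5.2.** *We have $R\cong\mathbb C[[X,Y,Z,T]]/(f)$, where $f=f_0+(\text{terms of higher weight})$.*

*Proof.* Put $A=\mathbb C[a][[z,y]]$, $B=\mathbb C[b][[w,v]]$ and $A'=\mathbb C[a^{\pm1}][[z,y]]$. Let $\phi,\phi_0\colon B\to A'$ be the gluing maps for $P$ and $P_0$. Then
$$R=\{g\in B:\phi(g)\in A\}.$$
Filter $R\subset A$ by weight. The two gluing isomorphisms agree up to terms of higher weight, as do their inverses. So the initial form of an element of $R$ lies in $R_0$.

Conversely, let $g_d\in R_0\subset B$ be homogeneous of weight $d$. By (7), $A'=A+\phi_0(B)$, and this holds weight by weight. So for $e>d$ we can successively choose $g_e\in B$ of weight $e$ such that the weight $e$ part of $\phi(g_d+\dots+g_e)$ lies in $A$.

A monomial of weight $e>0$ in $B$ has degree at least $e/8$ in $w,v$. Hence $g=\sum g_e$ converges in $B$. The series $\phi(g)$ has no negative powers of $a$, so $g\in R$.

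Thus $\operatorname{gr}R=\mathbb C[X,Y,Z,T]/(f_0)$. Lifting the four generators and the relation proves the lemma. ∎

### 5.3 The non-isolated perturbations

Let $J$ be the Jacobian ideal of $f_0$. A higher-weight homogeneous term of $f$ that lies in $J$ can be removed by a coordinate change, at the cost of terms of still higher weight. Successive such changes converge.

**Case (D).** Here $J=(T,Y^2,X^2,XZ)$. The quotient by $J$ has basis $X$, $XY$, $Z^i$, $YZ^i$. The first two have weight less than $12$, so we may assume
$$f=T^2-ZX^2+Y^3+\alpha(Z)Y+\beta(Z),\qquad\operatorname{ord}\alpha\ge2,\quad\operatorname{ord}\beta\ge3.$$

The only singular point with $Z=0$ is the origin. So along a branch of the singular curve we have $Z\ne0$ and $X=0$, and $Y$ is a multiple root of $Y^3+\alpha Y+\beta$. A multiple root of a cubic lies in its coefficient field. This one is integral and vanishes at $Z=0$, so it is some $\gamma\in Z\mathbb C[[Z]]$.

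Translating $Y$ by $\gamma$ turns the cubic into $Y^2(Y+3\gamma)$. If $\gamma\ne0$, change $Z$ by a unit factor so that $3\gamma=Z^m$, and absorb that unit into $X^2$. This is the equation of type D. The case $\gamma=0$ is $m=\infty$.

**Case (E).** The prime ideal of the curve $\Gamma=\{(t^3,t^4,t^5,0)\}$ is $\mathfrak p=(T,u_1,u_2,u_3)$, where
$$u_1=Y^2-XZ,\qquad u_2=X^3-YZ,\qquad u_3=Z^2-X^2Y.$$
These satisfy
$$Zu_1+Yu_2+Xu_3=0,\qquad X^2u_1+Zu_2+Yu_3=0.$$
Differentiation gives $J=(T,\ u_3,\ Xu_1,\ 5Xu_2+Yu_1)$. So in $\mathfrak p/J$ we have
$$Xu_1=0,\qquad Yu_1=-5Xu_2,\qquad Zu_1=-Yu_2,\qquad Zu_2=0.$$
It follows that $X^2u_2=XYu_2=Y^2u_2=0$ there. Hence $\mathfrak p/J$ is spanned by $u_1,u_2,Xu_2,Yu_2$, of weights $16,18,24,26$. In particular $J$ has zero set $\Gamma$, and $J$ agrees with $\mathfrak p$ in all weights greater than $30=\operatorname{wt}f_0$.

Suppose $f=f_0+h+\cdots$, where $h\ne0$ is the next homogeneous term and has weight $d>30$. We claim that $h\in J$.

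Since the singularity is not isolated, $f$ and its partial derivatives vanish along a nonzero formal arc $(\gamma_1(s),\dots,\gamma_4(s))$ through the origin. Let $e_i$ be the weights of the coordinates, and put $\mu=\min_i(\operatorname{ord}\gamma_i)/e_i$. Let $c\ne0$ be the point whose $i$th coordinate is the coefficient of $s^{\mu e_i}$ in $\gamma_i$. If a power series vanishes along the arc, then its initial form vanishes at $c$.

Applied to the partial derivatives of $f$, this gives $c\in\Gamma$. Now let $\theta$ be the weighted Euler vector field. The series $\theta f-30f$ vanishes along the arc and has initial form $(d-30)h$. So $h(c)=0$. Since $\Gamma\setminus\{0\}$ is a single $\mathbb C^*$-orbit, $h\in\mathfrak p$, and therefore $h\in J$.

We can thus remove $h$ and repeat. In the limit $f=f_0$, the equation of type E.

### 5.4 End of the proof of Theorem C

*The base determines the contraction.* Let $D$ be the reduced exceptional divisor of $\mathcal X$. Since $H^0(\mathcal O(D))=R$, every section of $\mathcal O(D)$ vanishes on $D$. As in Lemma 5.1, $H^1(\mathcal O)=0$ implies that line bundles of nonnegative degree on $C$ are globally generated. So $D\cdot C<0$, and
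$$\mathcal X=\operatorname{Proj}\bigoplus_{m\ge0}H^0(\mathcal X,\mathcal O(-mD)).$$
Any two crepant resolutions of $R$ are isomorphic in codimension one. So this graded ring, and hence $\mathcal X$, is determined by $R$.

*Each base occurs, with the stated $\Lambda^{\rm ab}$.* Type A is the product of a line with the resolution of an $A_1$ singularity. Type E is the model $M_0$, for which $W$ is $p^3+pq^3$ up to rescaling.

For type D, blow up $(X,Y,T)$ and write $(X,Y,T)=\rho\cdot(x,y,t)$. The result is the hypersurface
$$t^2-Zx^2+y^2(\rho y+Z^m)=0\quad\text{in}\quad\operatorname{Tot}\mathcal O_{\mathbb P^2}(-1)\times\mathbb A^1_Z .$$
It is crepant by adjunction. Its reduced central fibre is the line $\rho=Z=t=0$, and it is smooth along that line.

The deformations of this line in the ambient space are given by $\rho=0$, $t=px+qy$, with $Z$ constant. Such a line lies on the hypersurface exactly when
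$$Z=p^2,\qquad pq=0,\qquad q^2+Z^m=0.$$
This gives the algebra in the table.

Finally, the algebras in the table are pairwise non-isomorphic. The finite dimensional ones have dimensions $2m+2$ and $7$. The other two have embedding dimensions one and two. So $\Lambda^{\rm ab}$ determines $R$, while $R$ determines $\mathcal X$ and hence $\Lambda$. ∎
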